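\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\vvo}{\langle v_0\rangle}
\newcommand{\ww}{\langle w\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title[The Landau equation in bounded domains with large data]{Local well-posedness for the Landau and Vlasov--Poisson--Landau equations in bounded domains with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the initial-boundary value problem for the inhomogeneous Landau equation, with or without a self-consistent field, for data of arbitrary size. The known theory of bounded solutions in domains is perturbative, and the known large-data theory is set in the torus or the whole space. We construct a bounded solution, locally in time, from every measurable datum with sub-exponential decay in velocity. The result covers all potentials from Coulomb to $\gamma=1$, all bounded $C^2$ domains, and all mixtures of specular reflection, diffuse reflection and inflow. The wall temperature may vary by any amount.

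The solution is classical in the interior, and is unique, if the data are also H\"older continuous, compatible with the boundary condition, and free of vacuum.

The proofs use a moving sub-exponential barrier, corrected at the wall, whose reciprocal serves as an energy weight. Uniqueness needs no continuity at the grazing set. It follows from a Hardy inequality for velocity averages near the boundary.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns a plasma confined to a bounded domain $\Omega\subset\R^3$ with $C^2$ boundary. Its distribution function $f(t,x,v)\geq0$ obeys
\begin{equation}\label{e:main}
\partial_t f+v\cdot\nabla_x f+E^f\cdot\nabla_v f=Q(f,f),
\end{equation}
where
\[
Q(g,f)=\nabla_v\cdot\int_{\R^3}a(v-w)\,[g(w)\nabla f(v)-f(v)\nabla g(w)]\dd w,\qquad a(z)=|z|^\gamma(|z|^2I-z\otimes z).
\]
We allow every $\gamma\in[-3,1]$, the Coulomb case being $\gamma=-3$. The field is $E^f=-\kappa\nabla_x\Phi$, where $-\Delta\Phi=\int f\dd v$ in $\Omega$, $\Phi=0$ on $\partial\Omega$, and $\kappa\in\R$. Thus $\kappa=0$ gives the Landau equation, and $\kappa\neq0$ gives the Vlasov--Poisson--Landau system.

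Let $n(x)$ be the outer unit normal. For $x\in\partial\Omega$ and $v\cdot n(x)<0$, we impose
\begin{equation}\label{e:bc}
f(t,x,v)=\iota_s(x)f(t,x,R_xv)+\iota_d(x)M(x,v)\,j(f)(t,x)+\iota_0(x)f_b(t,x,v),
\end{equation}
with
\[
R_xv=v-2(v\cdot n)n,\qquad M(x,v)=\frac{e^{-|v|^2/(2\theta(x))}}{2\pi\theta(x)^2},\qquad j(f)=\int_{v\cdot n>0}f\,v\cdot n\dd v.
\]
The coefficients $\iota_s,\iota_d,\iota_0\geq0$ are measurable and add up to $1$. The wall temperature $\theta$ is measurable, with $0<\theta_0\leq\theta\leq\theta_1$, and $f_b\geq 0$ is a given inflow. Maxwell's condition is the case $\iota_0=0$, and an absorbing wall is the case $\iota_0=1$, $f_b=0$.

Without a boundary, the Landau equation can be solved for a short time from large data. This was shown in \cite{HY,HST1,Ch} for regular data, and in \cite{HST2,ST} for bounded data. With a boundary, bounded solutions have been constructed near a Maxwellian \cite{GHJO,DGY,CM}. To our knowledge, two questions have remained open, even for $\kappa=0$ and a ball:
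\begin{enumerate}
\item Does a large initial datum launch a bounded solution of \eqref{e:main}--\eqref{e:bc}?
\item Is that solution determined by its data?
\end{enumerate}
We answer the first question for all bounded data with sub-exponential decay. We answer the second for compatible H\"older data without vacuum. Neither answer uses convexity of $\Omega$ or any smallness.

Our starting point is an idea of Snelson and Taylor \cite{ST}, who treat hard potentials on the torus. They use a weight $e^{-(\rho-\sigma t)\vv^\beta}$ whose exponent is spent as time passes. The time derivative of this weight pays for the velocity moments lost in the collision term, both in comparison arguments and in energy estimates. We show that it also pays for a wall. A Gaussian corrector turns the weight into a supersolution of \eqref{e:bc}, and the errors this creates are absorbed in the same way.

\subsection{Main results}

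Throughout, $\vv=\sqrt{1+|v|^2}$, and $\beta\in(0,1]$ is a fixed exponent with $\beta\geq\gamma$. We write $Y=\partial_t+v\cdot\nabla_x$, $\Sigma=(0,T)\times\partial\Omega\times\R^3$, and $\Sigma_\pm=\Sigma\cap\{\pm v\cdot n>0\}$. The coefficients $\bar a^f$ and $\bar b^f$ are defined in Section \ref{s:notation}.

A \emph{weak solution} on $[0,T]$ is a function $f\geq0$ together with a nonnegative trace on $\Sigma$, also denoted by $f$. Both must be bounded by $Ke^{-\rho'\vv^\beta}$ for some $K,\rho'>0$. The trace must satisfy \eqref{e:bc} a.e.\ on $\Sigma_-$, and
\begin{equation}\label{e:weak}
\int_0^T\!\!\int_{\Omega\times\R^3}f\,\big[Y\psi+\tr(\bar a^fD_v^2\psi)+(2\bar b^f+E^f)\cdot\nabla_v\psi\big]+\int_{\Omega\times\R^3}f_0\,\psi(0)=\int_\Sigma f\psi\,v\cdot n
\end{equation}
must hold for all $\psi\in C_c^\infty([0,T)\times\R^6)$. We call $f$ an \emph{energy solution} if, in addition, $\nabla_vf\in L^2((0,T)\times\Omega\times B_R)$ for every $R$.

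We say that $f_0$ is \emph{free of vacuum} if, for each $x_0\in\overline\Omega$, there are $v_0\in\R^3$ and $\delta,r>0$ such that
\begin{equation}\label{e:P}
f_0\geq\delta\ \text{ a.e.\ on }(B_r(x_0)\cap\Omega)\times B_r(v_0),\qquad\text{and}\qquad v_0\cdot n(x_0)>0\ \text{ if }x_0\in\partial\Omega.
\end{equation}

Our first theorem gives existence.

\begin{theorem}\label{t:existence}
Let $\gamma\in[-3,1]$, and let $f_0$ and $f_b$ be measurable, with
\[
0\leq f_0,\ f_b\leq K_0e^{-\rho\vv^\beta}
\]
for some $K_0,\rho>0$. There is a constant $C$, depending only on $\gamma,\beta,\rho,\kappa,\theta_0,\theta_1$ and $\Omega$, for which the following holds. With $\sigma=C(1+K_0)$ and $T=\rho/(2\sigma)$, problem \eqref{e:main}--\eqref{e:bc} has a weak solution on $[0,T]$, and
\[
0\leq f(t,x,v)\leq CK_0e^{-(\rho-\sigma t)\vv^\beta}.
\]
If $f_0$ is free of vacuum, then there is $T_1\in(0,T]$ such that $f$ is an energy solution on $[0,T_1]$, locally H\"older continuous in $(0,T_1]\times\Omega\times\R^3$.
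\end{theorem}

The second theorem gives regularity and uniqueness. Here $d(x)$ is the distance to $\partial\Omega$.

\begin{theorem}\label{t:uniqueness}
In the setting of Theorem \ref{t:existence}, suppose that $f_0$ is free of vacuum. Suppose also that $f_0,f_b,\iota_s,\iota_d,\theta$ are uniformly H\"older continuous, and that $f_0$ satisfies \eqref{e:bc} at $t=0$.

Then $Yf$ and $D_v^2f$ are locally H\"older continuous in $(0,T_1)\times\Omega\times\R^3$, and for some $\alpha\in(0,1)$ and $C>0$,
\begin{equation}\label{e:W}
W(t,x):=\int_{\R^3}e^{(\rho/4)\vv^\beta}|\nabla_vf|^2\dd v\leq C\big(t^{\alpha-1}+d(x)^{\alpha-1}\big),\qquad 0<t<T_1.
\end{equation}
If $T'\leq T_1$ and $g$ is any energy solution on $[0,T']$ with the same data, then $g=f$.
\end{theorem}

We add some remarks on the hypotheses.
\begin{itemize}
\item For continuous data that satisfy \eqref{e:bc} with $\iota_0f_b=0$, condition \eqref{e:P} says only that $\int f_0\dd v>0$ on $\overline\Omega$.
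\item When $\iota_0=0$, the compatibility condition holds if $f_0=c(x)M(x,v)$ on $\partial\Omega$. It does not constrain $f_0$ inside $\Omega$.
\item The competitor $g$ is not assumed to be continuous or bounded below. The proof also gives continuous dependence on the initial datum (Proposition \ref{p:stability}).
\item Both theorems are local in time. We make no uniqueness claim for data that are merely bounded, are incompatible, or contain vacuum.
\end{itemize}

\subsection{Related work}

The near-equilibrium theory began with Guo's work on the torus \cite{Guo}. It was extended to a channel in \cite{DLSS}, to specular walls in \cite{GHJO,DGY}, and to the Vlasov--Poisson--Landau system with specular walls in \cite{DGOY}. Carrapatoso and Mischler \cite{CM} constructed global solutions near equilibrium under Maxwell's condition. Global well-posedness in bounded domains is also the subject of the recent preprint \cite{OW}.

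For large data in domains, Mischler \cite{Mi} constructed renormalized solutions of the cutoff Boltzmann and Vlasov--Poisson--Fokker--Planck equations. Ouyang and Silvestre \cite{OS} proved conditional $L^\infty$ bounds for the non-cutoff Boltzmann equation. Pointwise barriers also underlie the recent continuation criteria of \cite{GHS}.

For linear kinetic Fokker--Planck equations with rough coefficients, interior H\"older estimates are due to Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. Boundary estimates were proved by Silvestre \cite{Si} and Zhu \cite{Zhu}. We will use only the interior theory.

\subsection{Difficulties and proof strategy}

\subsubsection{Existence}
The constructions in \cite{HST2,ST} approximate by solutions in high-order Sobolev spaces. That route is closed here, since kinetic solutions have limited regularity at the grazing set $\{v\cdot n=0\}$. Also, a barrier that depends only on $(t,|v|)$ need not dominate its own diffuse reflection.

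We therefore raise the barrier of \cite{ST} on incoming velocities, and let the added part vanish across a thin layer of outgoing ones. The layer carries little flux. Weights that depend on $v\cdot n(x)$ were used at Maxwell walls in \cite{CM}. A short time delay then reduces the construction to linear inflow problems.

\subsubsection{Regularity near the wall}
As in \cite{HST2,ST}, we combine a H\"older modulus with Schauder estimates to bound derivatives of $f$ by a subcritical power. We obtain the modulus by following characteristics backward, first for outgoing velocities and then for incoming ones. Its constant may blow up polynomially at the grazing set. This does no harm, since we only need integrals over $v$.

\subsubsection{Uniqueness}
The difference $h$ of two solutions is forced by $\nabla_v\cdot(\bar a^h\nabla_vf)$. On the torus one controls this term through a bound on derivatives of $f$ that is uniform in $x$. Estimate \eqref{e:W} is not uniform, and $h$ does not vanish at the wall. Moreover, the energy estimate gives no control of the trace of $h$ when the reflection is specular. (See \cite{AAMN} for the difficulties with traces in the kinetic energy space.) However, $\bar a^h$ is a velocity average. We prove that such averages are square integrable against $d^{\alpha-1}$ for every $\alpha>0$, whatever the boundary condition. This closes the estimate.

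\subsection{Notation}\label{s:notation}

Set $\bar a^g=a*g$ and $\bar b^g=-2(|z|^\gamma z)*g$, with convolutions in $v$. Set $\bar c^g=2(\gamma+3)|z|^\gamma*g$ if $\gamma>-3$, and $\bar c^g=8\pi g$ if $\gamma=-3$. Then $\bar b^g=\nabla_v\cdot\bar a^g$ and $\bar c^g=-\nabla_v\cdot\bar b^g$. Equation \eqref{e:main} reads $Yf=\cQ_ff$, where
\[
\cQ_gu=\nabla_v\cdot\big(\bar a^g\nabla_vu-(\bar b^g+E^g)u\big)=\tr(\bar a^gD_v^2u)-E^g\cdot\nabla_vu+\bar c^gu.
\]

We extend $d$ as the signed distance, positive in $\Omega$. It is $C^2$ on $\{|d|\leq d_0\}$ for some $d_0\in(0,1)$. We extend $n$ to a bounded Lipschitz field that equals $-\nabla d$ there.

Points are written $z=(t,x,v)$, and $|z-z'|$ is the Euclidean distance. The kinetic cylinders are
\[
Q_r(z_0)=\{t_0-r^2<t\leq t_0,\ |x-x_0-(t-t_0)v_0|<r^3,\ |v-v_0|<r\},\qquad Q_r=Q_r(0).
\]
The word \emph{locally}, applied to a bound or an $L^2$ norm, means for $v$ in bounded sets, up to the boundary in $(t,x)$. The constants $C,p$ may increase from line to line, and $c,\alpha>0$ may decrease.

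\subsection{Outline of the paper}
Section \ref{s:prelim} collects linear tools. Section \ref{s:barrier} builds the barrier, Section \ref{s:lower} treats lower bounds, and Section \ref{s:existence} proves Theorem \ref{t:existence}. Section \ref{s:holder} establishes \eqref{e:W}, and Section \ref{s:uniqueness} proves uniqueness. Appendix \ref{s:a} adapts the known interior estimates to our equation.

\section{Preliminaries and known results}\label{s:prelim}

\subsection{Coefficient bounds}

Define the matrix $A_*(v)$ by $A_*(v)\xi\cdot\xi=\vv^\gamma(|\xi|^2+|v\wedge\xi|^2)$. The following bounds are well known; compare \cite{HST1}.

\begin{lemma}\label{l:abc}
If $0\leq g\leq K\vv^{-10}$ on $\Omega\times\R^3$, then
\[
0\leq\bar a^g\leq CKA_*,\quad|\nabla_v\bar a^g|+|\bar b^g|\leq CK\vv^{\gamma+1},\quad0\leq\bar c^g\leq CK\vv^\gamma,\quad|E^g|\leq CK.
\]
If also $g(x,\cdot)\geq\delta$ on $B_r(v_0)$, then $\bar a^g(x,\cdot)\geq cA_*$, with $c$ depending on $\gamma,\delta,r,|v_0|$.
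\end{lemma}

\begin{proof}
We have $a(v-w)\xi\cdot\xi=|v-w|^\gamma|(v-w)\wedge\xi|^2$. Where $|v-w|\geq\vv/2$, this is at most $C\ww^3A_*(v)\xi\cdot\xi$. The remaining region contributes at most $CK\vv^{\gamma-5}|\xi|^2$. The same splitting bounds $\nabla_v\bar a^g$, $\bar b^g$ and $\bar c^g$. Elliptic $W^{2,q}$ estimates give
\begin{equation}\label{e:field}
\|E^g\|_{C^{1/2}(\overline\Omega)}\leq C\Big\|\int g\dd v\Big\|_{L^\infty(\Omega)},\qquad\|E^g\|_{L^2(\Omega)}\leq C\Big\|\int g\dd v\Big\|_{L^2(\Omega)},
\end{equation}
for $g$ of either sign.

For the lower bound, choose a ball $B_{r/4}(w_0)\subset B_r(v_0)$ at distance at least $r/4$ from $v$. On it, $|v-w|$ is comparable to $\vv$. The mean of $|(v-w)\wedge\xi|^2$ over this ball is $|(v-w_0)\wedge\xi|^2+cr^2|\xi|^2$, which dominates a multiple of $|\xi|^2+|v\wedge\xi|^2$.
\end{proof}

\subsection{Traces}

Versions of the next lemma appear in \cite{Mi,Zhu}. For bounded functions the proof is short.

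\begin{lemma}\label{l:green}
Let $u$ be locally bounded, and let $Yu=\nabla_v\cdot F+S$ in $(0,T)\times\Omega\times\R^3$, with $\nabla_vu$, $F$, $S$ locally in $L^2$. Then $u\in C([0,T];L^2(\Omega\times B_R))$ for all $R$, and $u$ has a locally bounded trace on $\Sigma$. For $G\in C^2(\R)$ and Lipschitz $\psi$ with bounded support in $v$,
\begin{equation}\label{e:green}
\begin{split}
\Big[\int_{\Omega\times\R^3}G(u)\psi\Big]_{t_1}^{t_2}&+\int_{t_1}^{t_2}\!\!\int_{\partial\Omega\times\R^3}G(u)\psi\,v\cdot n\\
&=\int_{t_1}^{t_2}\!\!\int_{\Omega\times\R^3}\big[G(u)Y\psi-F\cdot\nabla_v(G'(u)\psi)+SG'(u)\psi\big].
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity, we may work near one point of $[0,T]\times\overline\Omega$. Mollify in $(t,x)$ only, with a kernel supported in a cone that points into $(0,T)\times\Omega$. This commutes with $Y$ and $\nabla_v$. So the mollified functions $u_\eps$, and their differences, satisfy \eqref{e:green} with mollified $F$ and $S$. Also $u_\eps,\nabla_vu_\eps,F_\eps,S_\eps$ converge locally in $L^2$.

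Apply \eqref{e:green} to $u_\eps-u_{\eps'}$ with $G(s)=s^2$. Cutoffs $\psi$ that vanish near $\partial\Omega$, together with the $L^\infty$ bound, show that $u_\eps$ is locally Cauchy in $C_tL^2$. Next, take $\psi$ to be a cutoff times $v\cdot n(x)$. This shows that the boundary values are locally Cauchy in $L^2$ with weight $(v\cdot n)^2$. They are bounded, so we can pass to the limit in \eqref{e:green}.
\end{proof}

Taking $G(s)=s$ shows that, for an energy solution, this trace and this initial value agree with those in \eqref{e:weak}.

\subsection{The linear inflow problem}

\begin{lemma}\label{l:inflow}
Let $A,B,k$ be measurable and locally bounded, with $A$ symmetric, $A\geq\eta I$ for some $\eta>0$, and $k\geq0$. Let $w_0$ and $w_b$ take values in $[0,1]$. Then
\[
Yw=\nabla_v\cdot(A\nabla_vw)+B\cdot\nabla_vw-kw,\qquad w(0)=w_0,\qquad w=w_b\ \text{ on }\Sigma_-
\]
has a solution with $0\leq w\leq1$ and $\nabla_vw$ locally in $L^2$.
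\end{lemma}

\begin{proof}
Add $\eps\Delta_xw$ to the right-hand side, and solve in $\Omega\times B_{1/\eps}$ with the conditions
\[
w=0\ \text{ on }\{|v|=1/\eps\},\qquad\eps\partial_nw+(v\cdot n)_-(w-w_b)=0\ \text{ on }\partial\Omega.
\]
This is a uniformly parabolic problem, and it has a variational solution. When we test with $(w-1)_+$, the boundary terms add up to at least $\frac12\int|v\cdot n|(w-1)_+^2$. So Gr\"onwall's lemma gives $w\leq1$, and $w\geq0$ follows in the same way. Testing with $w\chi(v)^2$, for a cutoff $\chi$, bounds $\int\chi^2(|\nabla_vw|^2+\eps|\nabla_xw|^2)$ uniformly in $\eps$.

After integrating the transport term by parts, the boundary term in the weak formulation is $\int[(v\cdot n)_+w-(v\cdot n)_-w_b]\psi$. Hence any weak limit as $\eps\to0$ solves the problem.
\end{proof}

\subsection{Regularity estimates}

The following consequence of the interior theory is proved in Appendix \ref{s:a}.

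\begin{proposition}\label{p:interior}
Let $f$ be an energy solution on $[0,T_1]$ with $\bar a^f\geq cA_*$. Let $r\leq1$ and $Q_r(z_0)\subset(0,T_1]\times\Omega\times\R^3$. There are $C,p,\alpha$, independent of $z_0$ and $r$, with the following properties.
\begin{enumerate}
\item[(a)] For $0<r'\leq r$,
\[
\osc_{Q_{r'}(z_0)}f\leq C\vvo^p(r'/r)^\alpha\sup_{Q_r(z_0)}f.
\]
\item[(b)] Suppose that $\bar a^f$, $E^f$ and, when $\gamma>-3$, $\bar c^f$ have H\"older norms at most $C'\vvo^3$ on $Q_r(z_0)$, for a fixed exponent. Then $Yf$ and $D_v^2f$ are H\"older continuous on a smaller cylinder at $z_0$, and
\[
|\nabla_vf(z_0)|\leq C\vvo^p\Big(r^{-1}\osc_{Q_r(z_0)}f+r\sup_{Q_r(z_0)}f\Big).
\]
Here $C$ and $p$ also depend on $C'$ and on that exponent.
\end{enumerate}
\end{proposition}

\section{A barrier adapted to the wall}\label{s:barrier}

The next lemma is the basis of both existence and uniqueness. Its first term $\mu$ is the barrier of \cite[Section 3]{ST}.

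\begin{lemma}\label{l:barrier}
For each $\rho>0$ there are a function $\vartheta(x,v)\geq0$ and a constant $C_0$ with the following property. Let $K>0$ and $\sigma\geq C_0(1+K)$, and define
\[
\phi=\mu+\vartheta,\qquad\mu(t,v)=e^{-(\rho-\sigma t)\vv^\beta},\qquad0\leq t\leq\frac\rho{2\sigma}.
\]
Then $\phi\leq C_0\mu$ and $|\nabla_v\phi|\leq C_0\phi$. For $0\leq g\leq K\vv^{-10}$ and $\eta\in[0,1]$,
\begin{equation}\label{e:super}
Y\phi\geq\cQ_g\phi+\eta\Delta_v\phi.
\end{equation}
On $\Sigma_-$,
\begin{equation}\label{e:superbc}
\phi(t,x,v)\geq\phi(t,x,R_xv),\qquad\phi\geq M\,j(\phi).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth and nonincreasing, with $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. Let $J=j(e^{-(\rho/2)\vv^\beta})$, which is a constant. Set
\[
\vartheta=A\,e^{-|v|^2/(2\theta_1)}\,\zeta\Big(\frac{v\cdot n(x)}\delta\Big),\qquad A=\frac J{\pi\theta_0^2},\qquad\delta^2=\frac{\theta_0^2}{\theta_1}.
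\]
The first inequality in \eqref{e:superbc} holds because $\zeta$ is monotone. For the second, note that $j(\mu)\leq J$ and $j(\vartheta)\leq A\pi\theta_1\delta^2$. Thus, on $\Sigma_-$,
\[
Mj(\phi)\leq\frac{J+A\pi\theta_1\delta^2}{2\pi\theta_0^2}\,e^{-|v|^2/(2\theta_1)}=Ae^{-|v|^2/(2\theta_1)}=\vartheta.
\]

Since $\vartheta$ is Gaussian in $v$ and $\beta\leq1$,
\[
|v\cdot\nabla_x\vartheta|+\vv^3\big(\vartheta+|\nabla_v\vartheta|+|D_v^2\vartheta|\big)\leq Ce^{-\rho\vv^\beta}\leq C\mu.
\]
Also $|\nabla_v\mu|\leq C\mu$, and $D_v^2\mu\leq C\vv^{2\beta-4}\mu\,v\otimes v$ as matrices. Lemma \ref{l:abc} gives $\bar a^gv\cdot v\leq CK\vv^{\gamma+2}$. Using $\gamma\leq\beta\leq1$, we obtain
\[
\cQ_g\phi+\eta\Delta_v\phi-v\cdot\nabla_x\phi\leq C(1+K)\big(\vv^{\gamma+2\beta-2}+\vv^\gamma+1\big)\mu\leq C_0(1+K)\vv^\beta\mu.
\]
The right-hand side is at most $\partial_t\phi=\sigma\vv^\beta\mu$.
\end{proof}

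The same function controls the boundary term in an energy estimate. The argument is the convexity argument of Darroz\`es and Guiraud \cite{DG}.

\begin{lemma}\label{l:DG}
Let $h$ satisfy \eqref{e:bc} with $f_b=0$. At each $(t,x)$ where the integral converges absolutely,
\[
\int_{\R^3}\frac{h^2}\phi\,v\cdot n\dd v\geq0.
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $j(h)^2\leq j(\phi)\,j(h^2/\phi)$. Convexity and \eqref{e:superbc} then give, on $\Sigma_-$,
\[
\frac{h^2}\phi\leq\iota_s\frac{h(R_xv)^2}{\phi}+\iota_d\frac{M^2j(h)^2}\phi\leq\iota_s\frac{h^2}\phi(R_xv)+\iota_dM\,j\Big(\frac{h^2}\phi\Big).
\]
Integrate against $|v\cdot n|$, and use $\int_{v\cdot n<0}M|v\cdot n|\dd v=1$.
\end{proof}

\section{Lower bounds}\label{s:lower}

In this section, $u\geq0$ is bounded, $\nabla_vu$ is locally in $L^2$, and
\begin{equation}\label{e:linear}
Yu=\cQ_gu+\eta\Delta_vu,\qquad0\leq g\leq K\vv^{-10},\qquad\eta\in[0,1].
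\end{equation}
With $\cL=\tr((\bar a^g+\eta I)D_v^2)-E^g\cdot\nabla_v$, this reads $(Y-\cL)u=\bar c^gu$. We first record a local comparison principle that needs no ellipticity.

\begin{lemma}\label{l:compare}
Let $\psi$ be smooth, and let $w=\pm(u-\psi)$ on a time interval $[t_1,t_2]$. Assume that $w_+$ has bounded support in $v$, and that $(Y-\cL)w\leq0$ on $\{w>0\}$. If $w\leq0$ at $t=t_1$ and on $\Sigma_-$, then $w\leq0$.
\end{lemma}

\begin{proof}
Use \eqref{e:green} with $G(w)=w_+^3$, and a test function equal to $1$ on the support of $w_+$. The boundary term is nonnegative, and the diffusion term is dissipative. The drift contributes $-\int(\bar b^g+E^g)\cdot\nabla_vG(w)=-\int\bar c^gG(w)\leq0$. So $\int G(w)$ does not increase.
\end{proof}

The subsolution in the next proof is that of \cite[Lemma 4.1]{ST}. The condition $v_0\cdot n>0$ in \eqref{e:P} keeps its positive part away from $\Sigma_-$.

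\begin{lemma}\label{l:lower}
If $u(0)$ is free of vacuum, then there are $T_1,c>0$ such that $u(t)$ is free of vacuum and $\bar a^{u(t)}\geq cA_*$ for $0\leq t\leq T_1$. The constants depend only on $K$, the parameters of the equation, and the lower bounds \eqref{e:P} for $u(0)$.
\end{lemma}

\begin{proof}
Take $x_0,v_0,\delta,r$ as in \eqref{e:P}. After shrinking $r$, either $B_{2r}(x_0)\subset\Omega$, or $v\cdot n(x)>0$ on $B_{2r}(x_0)\times B_r(v_0)$. Define
\[
\psi=\delta\Big(1-\frac{|v-v_0|^2}{r^2}-\frac{|x-tv-x_0|^2}{r^2}\Big)-C_1t.
\]
For small $t$, the set $\{\psi>0\}$ lies in $B_{2r}(x_0)\times B_r(v_0)$, so it does not meet $\Sigma_-$. On this set, $Y\psi=-C_1\leq\cL\psi$ if $C_1$ is large. Since $\bar c^gu\geq0$, Lemma \ref{l:compare} gives $u\geq\psi$. Hence, for a short time,
\[
u\geq\delta/2\quad\text{on }(B_{r/4}(x_0)\cap\Omega)\times B_{r/4}(v_0).
\]
Cover $\overline\Omega$ by finitely many of the balls $B_{r/4}(x_0)$, and apply the last part of Lemma \ref{l:abc}.
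\end{proof}

\section{Existence}\label{s:existence}

We now combine the barrier with a delayed approximation.

\begin{proof}[Proof of Theorem \ref{t:existence}]
Choose $K=CK_0$ so that $K_0C_0e^{-(\rho/2)\vv^\beta}\leq K\vv^{-10}$. Let $\phi$ be given by Lemma \ref{l:barrier}, with $\sigma\geq C_0(1+K)$ of the form stated in the theorem.

For $\eta\in(0,1)$, we construct $f_\eta$ with $0\leq f_\eta\leq K_0\phi$, $f_\eta(0)=f_0$, and
\begin{equation}\label{e:approx}
Yf_\eta=\cQ_{g_\eta}f_\eta+\eta\Delta_vf_\eta,\qquad g_\eta(t)=f_\eta(t-\eta).
\end{equation}
On $\Sigma_-$ we impose \eqref{e:bc}, with the two reflection terms evaluated at time $t-\eta$. For $t<\eta$, we set $g_\eta=f_0$ and drop the reflection terms.

Suppose $f_\eta$ has been constructed up to time $m\eta$. On the next interval of length $\eta$, the function $g_\eta$ and the inflow are known, and $g_\eta\leq K\vv^{-10}$. Since $\phi$ increases with $t$, \eqref{e:superbc} shows that the inflow is at most $K_0\phi$. For $w=f_\eta/(K_0\phi)$, equation \eqref{e:approx} takes the form in Lemma \ref{l:inflow}, with
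\[
A=\bar a^{g_\eta}+\eta I,\qquad k=\phi^{-1}\big(Y\phi-\cQ_{g_\eta}\phi-\eta\Delta_v\phi\big).
\]
By \eqref{e:super}, $k\geq0$. So Lemma \ref{l:inflow} extends $f_\eta$ by one step, with the same bound, and finitely many steps reach time $T$.

Along a sequence $\eta\to0$, the functions $f_\eta$ and their traces converge weakly-$*$ in $L^\infty$. The limits, denoted by $f$, lie between $0$ and $K_0\phi$. The boundary condition is linear and the decay in $v$ is uniform, so $f$ satisfies \eqref{e:bc}.

To pass to the limit in the equation, write \eqref{e:approx} as
\[
Yf_\eta=D_v^2:\big((\bar a^{g_\eta}+\eta I)f_\eta\big)-\nabla_v\cdot\big((2\bar b^{g_\eta}+E^{g_\eta})f_\eta\big).
\]
The averaging lemma of \cite{DL} states the following. If $f_\eta$ is bounded in $L^2_{\rm loc}$, and $Yf_\eta$ is a sum of $v$-derivatives of bounded order of functions bounded in $L^2_{\rm loc}$, then $\int f_\eta\chi\dd v$ is precompact in $L^2_{\rm loc}$ for every $\chi\in C_c^\infty(\R^3)$. By the uniform bound and density, we deduce that
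\[
\int f_\eta\chi\dd v\to\int f\chi\dd v\quad\text{in }L^1((0,T)\times\Omega)\qquad\text{whenever }\chi e^{-(\rho/2)\vv^\beta}\in L^1(\R^3).
\]
The same holds for the time translates $g_\eta$. We take for $\chi$ the constant $1$ and, for each fixed $v$, the kernels that define $\bar a^g(v)$ and $\bar b^g(v)$. With \eqref{e:field} and dominated convergence, this shows that $\bar a^{g_\eta},\bar b^{g_\eta},E^{g_\eta}$ converge to $\bar a^f,\bar b^f,E^f$ locally in $L^1$. Therefore \eqref{e:weak} holds.

Finally, let $f_0$ be free of vacuum. The lower bounds in the proof of Lemma \ref{l:lower} hold for $f_\eta$ and $g_\eta$ on an interval $[0,T_1]$, uniformly in $\eta$. In particular, $\bar a^{g_\eta}\geq cA_*$ there. Formula \eqref{e:green}, with $G(s)=s^2$ and $\psi=\chi(v)^2$, now bounds $\nabla_vf_\eta$ locally in $L^2$, because the traces are bounded. So $f$ is an energy solution on $[0,T_1]$ and inherits the lower bounds. Proposition \ref{p:interior}(a) gives the H\"older continuity.
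\end{proof}

\section{H\"older regularity away from the grazing set}\label{s:holder}

From now on, the hypotheses of Theorem \ref{t:uniqueness} are in force, and $\cO=(0,T_1]\times\Omega\times\R^3$. We measure the distance to the grazing set by
\[
\omega(x,v)=\min\{1,\ d(x)+|v\cdot n(x)|\},\qquad\text{and we set}\qquad\Lambda=\vv/\omega.
\]
Since $|n|=1$ near $\partial\Omega$,
\begin{equation}\label{e:omega}
\sup_{x\in\overline\Omega}\int_{\R^3}\omega^{-s}e^{-c\vv^\beta}\dd v<\infty\qquad\text{for all }s<1,\ c>0.
\end{equation}
Our goal is the following modulus of continuity.

\begin{proposition}\label{p:holder}
There are $C,p,\alpha>0$ such that
\begin{equation}\label{e:holder}
|f(z)-f(z')|\leq C\Lambda(z)^p|z-z'|^\alpha,\qquad z,z'\in\cO.
\end{equation}
\end{proposition}

Take a weighted geometric mean of \eqref{e:holder} and the bound $f\leq Ce^{-(\rho/2)\vv^\beta}$. For each $s\in(0,1/4]$, and with new constants $C$ and $\alpha$ depending on $s$, we obtain
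\begin{equation}\label{e:holder2}
|f(z)-f(z')|\leq C\omega(z)^{-s}e^{-(\rho/4)\vv^\beta}|z-z'|^\alpha
\end{equation}
for all pairs with $|z-z'|\leq1$ that satisfy \eqref{e:holder}.

The proof of Proposition \ref{p:holder} compares $f(z)$ with the values that enter a thin tube around the backward characteristic. For $z=(t,x,v)\in\cO$ and $\tau\in(0,1]$, let $t_\tau=\max\{t-\tau,0\}$. The tube consists of the points $(t',x',v')$ with $x'\in\overline\Omega$ and
\[
t_\tau\leq t'\leq t,\qquad|v'-v|\leq\tau^{2/5},\qquad|x'-x+(t-t')v|\leq2\tau^{7/5}.
\]
Its \emph{entrance} $\Gamma_\tau(z)$ is the part that lies in $\{t'=t_\tau\}\cup\Sigma_-$.

\begin{lemma}\label{l:tube}
If $0\leq m\leq\|f\|_\infty$ and $|f-m|\leq e$ a.e.\ on $\Gamma_\tau(z)$, then $|f(z)-m|\leq e+C\vv^3\tau^{1/5}$.
\end{lemma}

\begin{proof}
As a function of $(t',x',v')$, define
\[
q=\tau^{-4/5}\big(|v'-v|^2+\tau^{-2}|x'-x+(t-t')v'|^2\big).
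\]
Then $Yq=0$. For $t_\tau\leq t'\leq t$, the set $\{q\leq1\}$ lies in the tube, and $|\nabla_{v'}q|+|D_{v'}^2q|\leq C\tau^{-4/5}$ on it. We compare $f$ with
\[
\psi_\pm=m\pm\big(e+\|f\|_\infty\,q+C_1\vv^3\tau^{-4/5}(t'-t_\tau)\big).
\]
The sets $\{f>\psi_+\}$ and $\{f<\psi_-\}$ are contained in $\{q<1\}$. For large $C_1$, Lemmas \ref{l:abc} and \ref{l:compare} give $\psi_-\leq f\leq\psi_+$. Evaluate at $z$, where $f$ is continuous and $q=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:holder}]
Write $\ell=|z-z'|$, $\omega=\omega(z)$ and $\Lambda=\Lambda(z)$. Since $f$ is bounded, we may assume $\ell\leq c\Lambda^{-N}$, with $N$ large and $c$ small. This makes every error term below that carries an extra power of $\ell$ negligible. Note that $d(x)\geq\omega/2$ or $|v\cdot n(x)|\geq\omega/2$. Near the boundary we use
\begin{equation}\label{e:ray}
d(x-sv)=d(x)+s\,v\cdot n(x)+O(s^2|v|^2).
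\end{equation}

\emph{Case 1: $\min\{t,d(x)\}\geq\ell^{1/4}$.} Let $\bar z=(\max\{t,t'\},x,v)$. Then $Q_r(\bar z)\subset\cO$ for $r=c(\ell^{1/4}/\vv)^{1/2}$. Both points lie in $Q_{r'}(\bar z)$ for $r'=C(\ell\vv)^{1/3}$. Since $r'/r\leq C\Lambda\ell^{5/24}$, Proposition \ref{p:interior}(a) gives \eqref{e:holder}.

\emph{Case 2: $t<\ell^{1/4}$, and either $d(x)\geq\omega/2$ or $v\cdot n(x)\geq\omega/2$.} Take $\tau=2\ell^{1/4}$. Neither tube meets $\Sigma_-$. So $\Gamma_\tau(z)$ and $\Gamma_\tau(z')$ lie in the initial slice, within distance $C\Lambda\tau^{2/5}$ of $z$. Apply Lemma \ref{l:tube} to both points, with $m=f_0(x,v)$.

\emph{Case 3: $t\geq\ell^{1/4}$, $d(x)<\ell^{1/4}$, and $v\cdot n(x)\geq\omega/2$.} Take $\tau=\ell^{1/2}$ for $z$, and $\tau+t'-t$ for $z'$. Again neither tube meets $\Sigma_-$. Both entrances lie in the top face of $Q_{r'}(z_1)$, where
\[
z_1=(t-\tau,\ x-\tau v,\ v),\qquad r'=2\tau^{2/5}.
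\]
Let $r=(\omega\tau/8)^{1/3}$. By \eqref{e:ray}, $d(x-sv)\geq s\omega/4>r^3$ for $\tau\leq s\leq\tau+r^2$. Also $\tau+r^2<\ell^{1/4}\leq t$. Hence $Q_r(z_1)\subset\cO$, and $r'/r\leq C\Lambda\ell^{1/30}$. Proposition \ref{p:interior}(a) bounds the oscillation of $f$ over the two entrances by $C\Lambda^p\ell^\alpha$. Now apply Lemma \ref{l:tube} with $m=f(z_1)$.

\emph{The boundary values.} Cases 1--3 prove \eqref{e:holder} whenever $v\cdot n(x)>-\omega/2$. So $f$ extends continuously to $\Sigma_+$, up to $t=0$, where it equals $f_0$. This extension is the trace of $f$, and it obeys \eqref{e:holder} and \eqref{e:holder2}.

By \eqref{e:holder2} and \eqref{e:omega}, the flux $j(f)$ is H\"older continuous on $[0,T_1]\times\partial\Omega$. Here the velocities that are outgoing at only one of two points $x,x'$ contribute $O(|x-x'|)$. The reflection $R_x$ preserves $\Lambda$, and is Lipschitz in $x$ with constant $C\vv$. It follows from \eqref{e:bc} that the trace on $\Sigma_-$ also obeys \eqref{e:holder}.

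By the compatibility condition, this trace tends to $f_0$ as $t\to0$. Hence \eqref{e:holder} holds for pairs of points in $\{t=0\}\cup\Sigma_-$. Indeed, a point $(t_2,x_2,v_2)\in\Sigma_-$ is joined to the initial slice through $(0,x_2,v_2)$.

\emph{Case 4: $\min\{t,d(x)\}<\ell^{1/4}$ and $v\cdot n(x)\leq-\omega/2$.} Take $\tau=8\ell^{1/4}/\omega$. If $t>\tau$, then $d(x)<\tau\omega/8$, and \eqref{e:ray} gives $d(x-\tau v)\leq-\tau\omega/4<-2\tau^{7/5}$. So the tube has no points at time $t-\tau$. The same argument applies to $z'$.

Thus both entrances lie in $\{t=0\}\cup\Sigma_-$, within distance $C\Lambda\tau^{2/5}$ of $z$. At their points, $\Lambda$ is at most $C\Lambda(z)$. The estimate for the boundary values and Lemma \ref{l:tube} complete the proof.
\end{proof}

We can now prove the first half of Theorem \ref{t:uniqueness}.

\begin{proof}[Proof of interior regularity and of \eqref{e:W}]
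The kernel of $\bar a^f$, and that of $\bar c^f$ when $\gamma>-3$, belong to $L^q_{\rm loc}$ for some $q>1$ and grow at most cubically. Use \eqref{e:holder2} with $s<1-1/q$, then H\"older's inequality and \eqref{e:omega}. We find that these coefficients are H\"older continuous in $z$ on sets of unit diameter, with norm at most $C\vv^3$. Likewise $\int f\dd v$ is H\"older continuous, and so is $E^f$ by \eqref{e:field}. Proposition \ref{p:interior}(b) therefore applies on every cylinder in $\cO$.

Given $z\in\cO$, let $m=\min\{t,d(x),1\}$ and $r=c(m/\vv)^{1/2}$. Then $Q_r(z)\subset\cO$, and this cylinder has diameter at most $m^{1/2}$. Proposition \ref{p:interior}(b) and \eqref{e:holder2}, with $s=1/4$, give
\[
|\nabla_vf(z)|\leq Cm^{(\alpha-1)/2}\,\omega^{-1/4}\vv^pe^{-(\rho/4)\vv^\beta}.
\]
Square this bound and integrate, using \eqref{e:omega}.
\end{proof}

\section{Uniqueness}\label{s:uniqueness}

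We begin with the Hardy inequality. It involves no boundary condition. In this section, norms and integrals are taken over $(t_0,t_1)\times\Omega\times\R^3$ unless indicated otherwise, and $t_1-t_0\leq1$.

\begin{lemma}\label{l:hardy}
Let $u$ be bounded, with $Yu=\nabla_v\cdot F+S$ and
\[
\cE:=\sup_t\|u(t)\|_{L^2(\Omega\times\R^3)}^2+\|\vv u\|_{L^2}^2+\|\vv\nabla_vu\|_{L^2}^2+\|F\|_{L^2}^2+\|S\|_{L^2}^2<\infty.
\]
For $\alpha\in(0,1)$ and $0<L\leq d_0$,
\[
\int_{\{d<L\}}d^{\alpha-1}\,|v\cdot n|^{1-\alpha/4}\,u^2\leq C_\alpha L^{\alpha/2}\cE.
\]
\end{lemma}

\begin{proof}
Write $y=v\cdot n(x)$, and define
\[
H(L)=\frac1L\int_{\{d<L\}}(|y|+L^{1/3})\,u^2.
\]
We claim that, for every $m\geq4$ and $L\leq d_0$,
\begin{equation}\label{e:iterate}
H(L/m)\leq C_1H(L)+C_m\cE,
\end{equation}
where $C_1\geq1$ does not depend on $m$.

Set $\delta=(L/m)^{1/3}$ and $\Theta(s)=\max\{-1,\min\{s,1\}\}$. Let $\Xi$ be the piecewise linear function with $\Xi(0)=0$, $\Xi=1$ on $[L/m,L/2]$, and $\Xi=0$ on $[L,\infty)$. The function $\psi=-\Xi(d)\Theta(y/\delta)$ vanishes on $\partial\Omega$. Since $v\cdot\nabla_xd=-y$,
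\[
Y\psi\geq\frac mL|y|\,1_{\{d<L/m,\ |y|\geq\delta\}}-\frac2L|y|\,1_{\{d<L\}}-\frac C\delta|v|^2\,1_{\{d<L,\ |y|<\delta\}}.
\]
We use $\psi$ in \eqref{e:green} with $G(s)=s^2$. A cutoff in $v$ can be inserted and removed because $\cE<\infty$. The result is
\[
\frac mL\int_{\{d<L/m,\ |y|\geq\delta\}}|y|u^2\leq2H(L)+C\cE+\frac2\delta\int_{\{d<L\}}|F||u|+\frac C\delta\int_{\{d<L,\ |y|<\delta\}}|v|^2u^2.
\]
The last term is at most $C\cE$, by the one-dimensional Sobolev inequality for $\vv u$ in the direction $n(x)$. By Young's inequality, the term before it is at most
\[
L^{-2/3}\int_{\{d<L\}}u^2+m^{2/3}\|F\|_{L^2}^2\leq H(L)+m^{2/3}\cE.
\]
For the remaining velocities, the Poincar\'e inequality in the direction $n(x)$ g<br>ives, at each $(t,x)$,
\[
\delta\int_{|y|<\delta}u^2\dd v\leq C\int_{\delta<|y|<2\delta}|y|u^2\dd v+C\delta^3\int|\nabla_vu|^2\dd v.
\]
Since $m\delta^3/L=1$, these estimates prove \eqref{e:iterate}.

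Now fix $m$ so large that $2C_1\leq m^{\alpha/4}$. Since $H(d_0)\leq C\cE$, iterating \eqref{e:iterate} gives $H(L)\leq C_\alpha L^{-\alpha/4}\cE$ for all $L\leq d_0$. Also $|y|^{1-\alpha/4}\leq L^{-\alpha/12}(|y|+L^{1/3})$. Therefore
\[
\int_{\{L/2\leq d<L\}}d^{\alpha-1}|y|^{1-\alpha/4}u^2\leq CL^{\alpha-\alpha/12}H(L)\leq C_\alpha L^{2\alpha/3}\cE.
\]
Summing over dyadic layers finishes the proof.
\end{proof}

Next we estimate the difference of two solutions, with the reciprocal of the barrier as the weight.

\begin{proposition}\label{p:stability}
Let $f$ be as in Theorem \ref{t:uniqueness}. Let $g$ be an energy solution on $[t_0,t_0+\tau_0]\subset[0,T_1]$ with the same boundary condition. Assume $g\leq K'e^{-\rho'\vv^\beta}$ and $\bar a^g\geq c'A_*$, and set $\tilde\rho=\min\{\rho/8,\rho'\}$. There are $\tau\in(0,\tau_0]$ and $C>0$, depending on $g$ only through $K',\rho',c',\tau_0$, such that
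\[
\sup_{t_0\leq t\leq t_0+\tau}\int_{\Omega\times\R^3}|f-g|^2(t)\leq C\int_{\Omega\times\R^3}e^{\tilde\rho\vv^\beta}|f-g|^2(t_0).
\]
\end{proposition}

\begin{proof}
Let $\phi$ be the barrier of Lemma \ref{l:barrier} for the exponent $\tilde\rho$, with time origin $t_0$ and with $\sigma$ adapted to $g$. We work up to $t_1=t_0+\tau$, where $\tau\leq\min\{1,\tau_0,\tilde\rho/(2\sigma)\}$. On this interval,
\begin{equation}\label{e:phi-size}
e^{-\tilde\rho\vv^\beta}\leq\phi\leq Ce^{-(\tilde\rho/2)\vv^\beta}.
\end{equation}
The difference $h=f-g$ satisfies \eqref{e:bc} with $f_b=0$, and
\[
Yh=\cQ_gh+\nabla_v\cdot F_0,\qquad F_0=\bar a^h\nabla_vf-(\bar b^h+E^h)f.
\]
Set $u=\vv^6h$ and $q=h/\phi$.

\emph{Step 1: the forcing term.} Define
\[
N(t,x)=\sup_v\vv^{-3}|\bar a^h(t,x,v)|,\qquad I=\int_{t_0}^{t_1}\!\!\int_\Omega WN^2\dd x\dd t.
\]
The function $N$ is bounded, so $I<\infty$ by \eqref{e:W}. We have $|a(v-w)|\leq C(|v-w|^{-1}+\vv^3\ww^3)$. For a unit vector $n$ and $0<\eps\leq1$,
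\[
\sup_v\int\big(|v-w|^{-2}+\ww^6\big)\ww^{-12}|w\cdot n|^{\eps-1}\dd w\leq C_\eps.
\]
To see this, integrate first over the planes normal to $n$. This leaves only a logarithmic singularity at $w\cdot n=v\cdot n$. Applying the Cauchy--Schwarz inequality with $\eps=1$ and $\eps=\alpha/4$, we get
\begin{equation}\label{e:N}
N^2\leq C\int u^2\dd v\quad\text{in }\Omega,\qquad N^2\leq C\int|v\cdot n|^{1-\alpha/4}u^2\dd v\quad\text{in }\{d<d_0\}.
\end{equation}
The kernel of $\bar b^h$ is at most $C(|v-w|^{-2}1_{|v-w|<1}+\vv^2\ww^2)$. So Young's inequality gives $\|\vv^{-4}\bar b^h\|_{L^2_v}\leq C\|u\|_{L^2_v}$. Together with \eqref{e:field}, \eqref{e:phi-size} and $\tilde\rho\leq\rho/8$, this yields
\begin{equation}\label{e:F0}
\int\vv^3\frac{|F_0|^2}\phi\leq CI+C\|u\|_{L^2}^2.
\end{equation}

\emph{Step 2: the energy estimate.} Let $J=\bar a^g\nabla_v\phi-(\bar b^g+E^g)\phi$, so that $\nabla_v\cdot J=\cQ_g\phi$. Then $\cQ_gh=\nabla_v\cdot(\phi\,\bar a^g\nabla_vq+qJ)$. Use \eqref{e:green} for $h$, with $G(s)=s^2$ and $\psi=\chi(v/R)^2/\phi$. Since $h^2/\phi$ decays faster than any power of $|v|$, the terms containing $\nabla\chi$ can be absorbed in the dissipation, up to errors that vanish as $R\to\infty$. In the limit,
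\[
\begin{split}
\Big[\int_{\Omega\times\R^3}\frac{h^2}\phi\Big]_{t_0}^t+\int_\Sigma\frac{h^2}\phi\,v\cdot n&+\int q^2(Y\phi-\cQ_g\phi)\\
&+\int\phi\,\bar a^g\nabla_vq\cdot\nabla_vq\leq C\int\vv^3\frac{|F_0|^2}\phi,
\end{split}
\]
where the time integrals run over $(t_0,t)$. We applied Young's inequality to $2\nabla_vq\cdot F_0$, using $\bar a^g\geq c'\vv^{-3}I$. The second term on the left is nonnegative by Lemma \ref{l:DG}, and the third by \eqref{e:super}. Set
\[
X_0=\int_{\Omega\times\R^3}\frac{h^2}\phi(t_0),\qquad X=\sup_t\int_{\Omega\times\R^3}\frac{h^2}\phi+\int\vv^{-3}\phi\,|\nabla_vq|^2.
\]
Then $X$ is finite, and \eqref{e:F0} gives
\begin{equation}\label{e:X}
X\leq C(X_0+\tau X+I).
\end{equation}

\emph{Step 3: the boundary layer.} Write $Yh=\nabla_v\cdot F_1$, where $F_1=\bar a^g\nabla_vh-(\bar b^g+E^g)h+F_0$. Then $u$ satisfies the equation in Lemma \ref{l:hardy}, with
\[
F=\vv^6F_1,\qquad S=-\nabla_v\vv^6\cdot F_1.
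\]
We have $|\nabla_vh|\leq\phi|\nabla_vq|+C|h|$, and by \eqref{e:phi-size} every power of $\vv$ is bounded by a multiple of $1/\phi$. So Lemma \ref{l:abc} and \eqref{e:F0} give $\cE\leq C(X+I)$.

Now insert \eqref{e:W} into $I$, and split $\Omega$ at $d=L$. By \eqref{e:N} and Lemma \ref{l:hardy},
\[
I\leq C\Big(\tau^\alpha+\frac\tau L\Big)X+CL^{\alpha/2}(X+I).
\]
The constant is independent of $L$ and $\tau$. Choose first $L$, and then $\tau$, small enough. Then $I$ is at most an arbitrarily small multiple of $X$, and \eqref{e:X} gives $X\leq CX_0$. The claim follows from \eqref{e:phi-size}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:uniqueness}]
By Lemma \ref{l:green}, $f$ and $g$ are continuous in time with values in $L^2$. Let $t_0$ be the largest time such that $f=g$ on $[0,t_0]$, and suppose $t_0<T'$. Since $t_0\leq T_1$, the function $g(t_0)=f(t_0)$ is free of vacuum. Lemma \ref{l:lower}, applied to $g$ from time $t_0$, gives $\bar a^g\geq c'A_*$ on some interval $[t_0,t_0+\tau_0]$. Proposition \ref{p:stability} then shows that $f=g$ beyond $t_0$, which is a contradiction.
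\end{proof}

\appendix

\section{Interior estimates}\label{s:a}

\subsection{Linear theory}

We use two known results. In both, $A$ is symmetric, with $\lambda_0I\leq A\leq\lambda_0^{-1}I$.

\begin{theorem}[\cite{GIMV}]\label{t:GIMV}
Let $u$ be a weak solution of $Yu=\nabla_v\cdot(A\nabla_vu)+B\cdot\nabla_vu+S$ in $Q_1$, with measurable coefficients and $|B|\leq\lambda_0^{-1}$. There are $C,\alpha>0$, depending only on $\lambda_0$, such that
\[
\|u\|_{C^\alpha(Q_{1/2})}\leq C\big(\|u\|_{L^2(Q_1)}+\|S\|_{L^\infty(Q_1)}\big).
\]
\end{theorem}

\begin{theorem}[\cite{IM}; see also \cite{HS}]\label{t:schauder}
Let $u$ be a smooth solution of $Yu=\tr(AD_v^2u)+B\cdot\nabla_vu+S$ in $Q_1$, where $A$ and $B$ have $C^\alpha$ norms at most $\lambda_0^{-1}$. There are $C,\alpha'>0$, depending only on $\lambda_0$ and $\alpha$, such that
\[
\|\nabla_vu\|_{L^\infty(Q_{1/2})}+\|Yu\|_{C^{\alpha'}(Q_{1/2})}+\|D_v^2u\|_{C^{\alpha'}(Q_{1/2})}\leq C\big(\|u\|_{L^\infty(Q_1)}+\|S\|_{C^\alpha(Q_1)}\big).
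\]
\end{theorem}

The H\"older norms here are Euclidean, which explains the change of exponent. By rescaling, both theorems hold for other pairs of nested cylinders.

Theorem \ref{t:schauder} extends to bounded weak solutions with $\nabla_vu\in L^2$, provided $A$ is Lipschitz in $v$. To see this, write the equation in divergence form, with drift $B'=B-\nabla_v\cdot A$. Extend and mollify the coefficients and the source. Solve in the whole space, with zero initial data,
\[
\begin{split}
Yw_k&-\nabla_v\cdot(A_k\nabla_vw_k)-B_k'\cdot\nabla_vw_k\\
&=\nabla_v\cdot\big(1_{Q_1}(A_k-A)\nabla_vu\big)+1_{Q_1}\big((B_k'-B')\cdot\nabla_vu+S_k-S\big).
\end{split}
\]
The energy estimate gives $w_k\to0$ in $L^2$. The functions $u+w_k$ solve the mollified equations in $Q_1$, so they are smooth by hypoellipticity. Theorems \ref{t:GIMV} and \ref{t:schauder} apply to them uniformly in $k$, and we pass to the limit.

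\subsection{Change of variables}

The ellipticity ratio of $\bar a^f$ grows with $|v|$. We remove this growth by the change of variables of \cite{CSS}.

\begin{proof}[Proof of Proposition \ref{p:interior}]
Let $P=A_*(v_0)^{1/2}$. Both $P$ and $P^{-1}$ have norm at most $\vvo^{3/2}$. Let $\lambda=c\vvo^{-N}r$, with $N$ large, and define
\[
u(t,x,v)=f\big(t_0+\lambda^2t,\ x_0+\lambda^2tv_0+\lambda^3Px,\ v_0+\lambda Pv\big).
\]
This change of variables maps $Q_1$ into $Q_r(z_0)$. In $Q_1$,
\[
Yu=\nabla_v\cdot(A\nabla_vu)-\lambda P^{-1}(\bar b^f+E^f)\cdot\nabla_vu+\lambda^2\bar c^fu,\qquad A=P^{-1}\bar a^fP^{-1},
\]
with the coefficients evaluated at the image point. The matrices $A_*(v)$ and $A_*(v_0)$ are comparable when $|v-v_0|\leq1$. So, by Lemma \ref{l:abc}, $A$ is uniformly elliptic, with constants independent of $z_0$. The other coefficients are bounded independently of $z_0$ if $N$ is large. Theorem \ref{t:GIMV} gives
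\begin{equation}\label{e:scaled}
\|u\|_{C^\alpha(Q_{1/2})}\leq C\sup_{Q_r(z_0)}f.
\end{equation}
The cylinder $Q_{r'}(z_0)$ is contained in the image of $Q_s$ for $s=C\vvo^pr'/r$. If $s\leq1/2$, then \eqref{e:scaled} gives (a). Otherwise (a) is trivial.

For (b), we use the nondivergence form
\[
Yu=\tr(AD_v^2u)-\lambda P^{-1}E^f\cdot\nabla_vu+\lambda^2\bar c^fu.
\]
The change of variables has Lipschitz constant at most $C\vvo^{3/2}\lambda$. So for large $N$, the H\"older norms of $A$ and of the drift are bounded independently of $z_0$. By \eqref{e:scaled}, the H\"older norm of $\lambda^2\bar c^fu$ on $Q_{1/2}$ is at most $C\lambda^2\vvo^3\sup_{Q_r(z_0)}f$. When $\gamma=-3$, this uses $\bar c^f=8\pi f$. Apply Theorem \ref{t:schauder} to $u-u(0)$ on $Q_{1/2}$, and use $\nabla_vf(z_0)=\lambda^{-1}P^{-1}\nabla_vu(0)$.
\end{proof}

\end{document}
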